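# The tensor product of categorical Kac–Moody representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a tensor product of abelian 2-representations of the full Kac–Moody 2-category, in every symmetrizable type and every characteristic. Under a homological condition that is automatic in finite type, it makes the 2-representations into a monoidal 2-category and solves the existence problem of Losev and Webster. Applied to simple 2-representations of any type, it recovers Webster's tensor product algebras. No higher homotopies are used.

## 1. Introduction

Brundan, Savage and Webster [BSW1] categorify the comultiplication of the Heisenberg algebra *generically*. Their functor gives a tensor product of two module categories only when the dots on the two factors have disjoint spectra. Abelian Heisenberg actions are Kac–Moody actions of type A [BSW2]. The excluded case therefore belongs to a basic problem going back to Crane–Frenkel [CF] and Rouquier: construct the tensor product of two 2-representations.

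### Previous results

- Webster [We] categorified tensor products of *simple* modules by explicit algebras. Losev and Webster [LW] characterized these categories axiomatically, and Lee [Le] extends the axioms to highest and lowest weight simple factors.
- For *arbitrary* factors, [LW, §3.2] gives axioms for a tensor product and states that the authors "can prove neither existence nor uniqueness".
- Rouquier has announced a general construction in an $A_\infty$ setting; see the account in [MT]. Explicit models are known for $\mathfrak{gl}(1|1)^+$ [MR], and for $\mathfrak{sl}_2$ when one factor is the two-dimensional representation [McM, ER].
- Aganagic [Ag, §9.10] describes work making the positive half of the quantum group into a Hopf category by means of Fukaya categories, with a resulting monoidal structure on categorified representations in that setting.

To my knowledge there was no tensor product of two arbitrary abelian 2-representations, even for $\mathfrak{sl}_2$.

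### New results

Fix an algebraically closed field $\Bbbk$ and a symmetrizable Kac–Moody algebra $\mathfrak g$. Its simple roots $\alpha_i$ ($i\in I$) are linearly independent, and $I$ may be infinite. Put $\mathsf Q^+=\sum\mathbb N\alpha_i$.

A *categorical module* is a category $\mathcal V=\bigoplus_\lambda\mathcal V_\lambda$ with an action of the Kac–Moody 2-category in which the dots are nilpotent. Each $\mathcal V_\lambda$ is the category of finite-dimensional modules over a finite-dimensional algebra. Call $\mathcal V$ *bounded* if its weights lie in finitely many sets $\lambda-\mathsf Q^+$.

For $m\in\mathcal V$ put $F^\alpha m=\bigoplus F_{i_1}\cdots F_{i_n}m$, summed over words of weight $\alpha$. Call $\mathcal V$ *regular* if it is bounded and every $F^\alpha m$ has finite projective dimension over the KLR algebra $H_\alpha$.

On $\mathcal V\boxtimes\mathcal W$, write $E_i',F_i'$ and $E_i'',F_i''$ for the two actions. Order pairs of weights by $(\mu,\nu)\le(\mu+\alpha,\nu-\alpha)$ for $\alpha\in\mathsf Q^+$.

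**Theorem A.** *For bounded $\mathcal V,\mathcal W$ there is a canonical bounded categorical module $\mathcal V\odot\mathcal W$ with the following properties.*

1. *It is filtered by Serre subcategories with subquotients $\mathcal V_\mu\boxtimes\mathcal W_\nu$. Let $\Delta$ denote the left adjoints of the quotient functors. For projective $p$ in a stratum, $\Delta p$ is a quotient of a projective, with kernel filtered by objects $\Delta q$ for projectives $q$ in higher strata.*
2. *For projective $m$ there are natural exact sequences*
$$0\to\Delta F_i''m\to F_i\Delta m\to\Delta F_i'm\to0,\qquad 0\to\Delta E_i'm\to E_i\Delta m\to\Delta E_i''m\to0.\tag{1}$$
3. *$K_0(\operatorname{proj}(\mathcal V\odot\mathcal W))\cong K_0(\operatorname{proj}\mathcal V)\otimes K_0(\operatorname{proj}\mathcal W)$, compatibly with the action of $\mathfrak g$.*

**Theorem B.** *If $\mathcal V$ is regular, then $\Delta$ is exact and (1) holds for all $m$. For $m$ of weight $(\mu,\nu)$ and $n$ of weight $(\mu+\alpha,\nu-\alpha)$,*
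$$\operatorname{Ext}^*_{\mathcal V\odot\mathcal W}(\Delta m,\Delta n)\cong\operatorname{Ext}^*(F''^\alpha m,F'^\alpha n),$$
*where the right side is computed in $H_\alpha$-modules in the ind-completion of $\mathcal V\boxtimes\mathcal W$.*

*Every bounded module in finite type or type $A_\infty$ is regular. So is the category $\mathcal L(\Lambda)$ of cyclotomic KLR modules in any type. Regular modules are closed under $\odot$.*

So in the regular case $\mathcal V\odot\mathcal W$ satisfies the axioms of [LW, §3.2]. Their order of factors is opposite to ours.

**Theorem C.** *Regular categorical modules form a monoidal 2-category under $\odot$. The 1-morphisms are the morphisms of 2-representations between categories of projectives.*

**Theorem D.** *$\mathcal L(\Lambda_1)\odot\dots\odot\mathcal L(\Lambda_r)$ is equivalent, as a categorical module, to the category of modules over Webster's tensor product algebra.*

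I do not construct a braiding, prove associativity without regularity, or compare $\odot$ with the constructions of Rouquier and Aganagic. Gradings are ignored throughout.

The idea of gluing $F'$ to $F''$ is Rouquier's. The new step is to record the gluing for all words in the $F_i$ at once, by short exact sequences. This makes the KLR action tautological. The main work is then to produce the $E_i$.

## 2. Conventions

### 2.1. KLR modules

Let $c_{ij}=\langle h_i,\alpha_j\rangle$. Fix the usual homogeneous polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$. Thus $Q_{ii}=0$, and for $i\ne j$ the leading term of $Q_{ij}$ in $u$ is $t_{ij}u^{-c_{ij}}$ with $t_{ij}\in\Bbbk^\times$.

The KLR category $\mathcal H$ [KL, Ro] has words in $I$ as objects. It is generated by dots $x:i\to i$ and crossings $\tau:ij\to ji$. Numbering strands from the left,
$$x_2\tau-\tau x_1=\tau x_2-x_1\tau=\delta_{ij},\qquad\tau^2=Q_{ij}(x_1,x_2),$$
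and $\tau_2\tau_1\tau_2-\tau_1\tau_2\tau_1$ is the usual polynomial in the dots. Each $H_\alpha$ is noetherian and free over its parabolic subalgebras.

A KLR module is a linear functor $Y$ from $\mathcal H$ to vector spaces. Put
$$\langle X\rangle=\mathcal H(X,-),\qquad(\mathrm r_XY)(Z)=Y(XZ),\qquad(F_iY)(X)=Y(Xi).$$

The induction product is $Y\circ Z=\bigoplus_w\tau_w\otimes Y\otimes Z$. Here $w$ runs over shuffles, which we view as words in two letters $\mathsf y,\mathsf z$. Sorting by the first or last letter gives the Mackey sequences [KL]
$$0\to\mathrm r_iY\circ Z\xrightarrow{\iota}\mathrm r_i(Y\circ Z)\xrightarrow{\pi}Y\circ\mathrm r_iZ\to0,\tag{2}$$
$$0\to Y\circ F_iZ\to F_i(Y\circ Z)\to F_iY\circ Z\to0.\tag{3}$$

The map $\iota$ prefixes $\mathsf y$. The map $\pi$ deletes an initial $\mathsf z$ and kills the other shuffles. Iterates of $\iota$, or of $\pi$, commute with the action of $\mathcal H$ on the removed strands, and likewise in (3). These maps are compatible with associativity of $\circ$, and the maps of (2) commute with those of (3). Moreover
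$$\pi\tau\iota=\iota\pi.\tag{4}$$
Indeed, $\tau_1$ sends $\tau_{\mathsf{yz}w}$ to $\tau_{\mathsf{zy}w}$ and preserves the span of the shuffles starting with $\mathsf{yy}$.

Induction is also coinduction in the opposite order [LV, Theorem 2.2]. Taking the coefficient of the longest shuffle gives
$$\operatorname{Hom}(M,Y\circ Z)\cong\{\text{natural maps }M(X_2X_1)\to Y(X_1)\otimes Z(X_2)\}.\tag{5}$$
The comparison of induction with coinduction is unitriangular in shuffle bases, so no finiteness is needed.

### 2.2. Adjoints

Suppose $\mathcal H$ acts by functors $F_i$ having left adjoints $L_i$, with unit $\eta$ and counit $\varepsilon$. Define $\sigma:L_iF_j\to F_jL_i$ by
$$F_i\sigma\circ\eta F_j=\tau L_i\circ F_j\eta.$$
Then $x\sigma-\sigma x=\delta_{ij}\eta\varepsilon$, where $x$ is the dot on $F_j$. Put
$$W_{ji}M=L_iF_jM\oplus\delta_{ij}M[u],\qquad\omega_{ji}=\big(\sigma,(x^k\eta)_{k\ge0}\big):W_{ji}M\to F_jL_iM.$$
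This map is $\Bbbk[u]$-linear if $u$ acts on the target by $x$ and on the source by $u(p,f)=(xp,uf+\varepsilon p)$. Call the action *bosonic* if every $\omega_{ji}$ is invertible.

An $\mathcal H$-equivariant functor $\Phi$ has a mate $\phi:L_i\Phi\to\Phi L_i$. The map $\phi\oplus1:W_{ji}\Phi\to\Phi W_{ji}$ is $u$-linear, and
$$F_j\phi\circ\omega=\Phi\omega\circ(\phi\oplus1).\tag{6}$$

An action of the Kac–Moody 2-category [Ro] is an action of $\mathcal H$, with $F_i$ lowering weights by $\alpha_i$, together with left adjoints $E_i$ satisfying two conditions. First, $\sigma$ is invertible for $i\ne j$. Second, on weight $\lambda$ with $d=\langle h_i,\lambda\rangle$, the appropriate one of
$$(\sigma,\varepsilon,\dots,\varepsilon x^{d-1}):E_iF_i\to F_iE_i\oplus1^{d},\qquad(\sigma,\eta,\dots,x^{-d-1}\eta):E_iF_i\oplus1^{-d}\to F_iE_i$$
is invertible. Then $E_i$ is also right adjoint to $F_i$ [Br].

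For nilpotent dots, define the $u$-linear map
$$\operatorname{ev}:W_{ii}M\to M[u^{\pm1}],\qquad(p,f)\mapsto f+\sum_{k\ge0}\varepsilon(x^kp)u^{-k-1}.$$
The second condition says exactly that
$$(\omega_{ii},\operatorname{ev}_{\ge-d}):W_{ii}M\to F_iE_iM\oplus u^{-d}M[u]\quad\text{is invertible.}\tag{7}$$

**Lemma 2.1.** *For $m$ of weight $\lambda$ in a categorical module, $\omega_{ii}$ is surjective. Its kernel $K(m)$ admits a natural $u$-linear isomorphism $s:m[u]\to K(m)$. The Laurent polynomial $\beta_m=\operatorname{ev}\circ s\in\operatorname{End}(m)[u^{\pm1}]$ has leading term $u^{-d}$.*

*Proof.* By (7), $\omega_{ii}$ is surjective and $\operatorname{ev}_{\ge-d}$ identifies $K(m)$ with $u^{-d}m[u]$. Lift $u^{-d}m$ to $K(m)$ and extend $u$-linearly to obtain $s$. Then $\operatorname{ev}_{\ge-d}\circ s$ is unitriangular. ∎

## 3. The construction

Boundedness is not needed in §§3–4. Let $\mathcal C=\mathcal V\boxtimes\mathcal W$, and let $\widehat{\mathcal C}$ be the corresponding category of all modules. Both actions extend to $\widehat{\mathcal C}$. For a word $X$, write $X'$ and $X''$ for the corresponding composites of the $F_i'$ and $F_i''$. We suppress these functors when they are applied to morphisms.

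Let $\mathcal M$ be the category of linear functors $\mathcal H\to\widehat{\mathcal C}$. Identify $\widehat{\mathcal C}$ with the functors supported on the empty word, and put $GM=M(\emptyset)$.

**Definition.** An object of $\mathcal D$ is an $M\in\mathcal M$ with morphisms
$$F_i'M\xrightarrow{\ a\ }\mathrm r_iM\xrightarrow{\ b\ }F_i''M\qquad(i\in I)\tag{8}$$
such that:

- (a) the iterates $a^X:X'M\to\mathrm r_XM$ are natural in $X\in\mathcal H$;
- (b) the iterates $b^X:\mathrm r_XM\to X''M$ are natural in $X\in\mathcal H$;
- (c) $ba=0$, and $b\tau a=ab$ as maps $F_i'M(jX)\to F_j''M(iX)$.

Let $\mathcal F\subset\mathcal D$ consist of the $M$ for which (8) is short exact and $GM\in\mathcal C$. Define $\widehat{\mathcal F}$ in the same way, requiring only that $GM$ involve finitely many weights. Both subcategories are closed under extensions.

Let $\mathcal M_a$ and $\mathcal M_b$ be the categories of $M$ carrying only $a$, subject to (a), or only $b$, subject to (b). Since $b$ amounts to a map $E_i''\mathrm r_iM\to M$, the categories $\mathcal M,\mathcal M_a,\mathcal M_b,\mathcal D$ are module categories over locally unital algebras. Limits and colimits are computed pointwise.

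The formula $(F_iM)(X)=M(Xi)$ defines an action of $\mathcal H$ on all these categories. We say that $M$ has weight $\lambda$ if each $M(X)$ has total weight $\lambda-\operatorname{wt}X$.

**Lemma 3.1.** *For $M\in\mathcal M_b$, the kernel $\kappa_iM$ of $b:\mathrm r_iM\to F_i''M$ lies in $\mathcal M_b$, with structure map $b\tau$. Put $\kappa_{Yi}=\kappa_i\kappa_Y$. The subobjects $\kappa_YM\subset\mathrm r_YM$ form a functor of $Y\in\mathcal H$ with values in $\mathcal M_b$.*

*Proof.* Suppose $bv=0$. Then $bb\tau v=\tau bbv=0$, so $b\tau$ lands in $F_j''\kappa_iM$. Also $b(fv)=0$ for any polynomial $f$ in the dots. Hence
$$b\tau_1x_2v=bx_1\tau_1v,\qquad b\tau_1x_1v=bx_2\tau_1v,\qquad b\tau_1\tau_2\tau_1v=b\tau_2\tau_1\tau_2v.$$
The second iterate of $b\tau$ is $bb\tau_2\tau_1$, so the first and third identities give (b) for $\kappa_iM$. The second says that the dot on $\kappa_iM$ is a morphism in $\mathcal M_b$.

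Finally, $\kappa_{ij}M=\{v:bv=b\tau v=0\}$ has structure map $b\tau_1\tau_2$. The crossing maps it to $\kappa_{ji}M$, and is a morphism by the third identity. ∎

Thus (c) says that $a$ is a morphism $F_i'M\to\kappa_iM$ in $\mathcal M_b$. Dually, for $M\in\mathcal M_a$ the cokernel $\partial_iM$ of $a$ lies in $\mathcal M_a$, with structure map $\tau a$. Then (c) says that $b:\partial_iM\to F_i''M$ is a morphism in $\mathcal M_a$.

Regard $\rho'(X)=X'$ and $\rho''(X)=X''$ as KLR modules with values in bimodules. For $N\in\mathcal M$ put
$$AN=\rho'\circ N,\qquad BN=N\circ\rho''.$$
That is, $AN$ is induced from $(X,Y)\mapsto X'N(Y)$, and $BN$ from $(Y,Z)\mapsto Z''N(Y)$. Since $\mathrm r_i\rho'=F_i'\rho'$ and $\mathrm r_i\rho''=F_i''\rho''$, we have $AN\in\mathcal M_a$ with $a=\iota$, and $BN\in\mathcal M_b$ with $b=\pi$.

**Lemma 3.2.**

1. *$A$ gives exact left adjoints to the forgetful functors $\mathcal M_a\to\mathcal M$ and $\mathcal D\to\mathcal M_b$.*
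2. *$B$ gives exact right adjoints to the forgetful functors $\mathcal M_b\to\mathcal M$ and $\mathcal D\to\mathcal M_a$.*
3. *$AB\cong BA$ as functors $\mathcal M\to\mathcal D$.*
4. *For $N\in\mathcal M$ (respectively $\mathcal M_a$) there is a natural, dot-equivariant exact sequence in $\mathcal M_b$ (respectively $\mathcal D$)*
$$0\to BF_i''N\to F_iBN\to BF_iN\to0.\tag{9}$$

*Proof.* By (5), a map $M\to BN$ in $\mathcal M$ is a natural family $f_{Z,Y}:M(ZY)\to Z''N(Y)$. It commutes with $b$ exactly when $f_{Z,Y}=f_{\emptyset,Y}b^Z$. This gives the first adjunction in part 2.

By (2) and (4), $b$ is surjective on $BN$, and
$$\kappa_YBN\cong B\mathrm r_YN\tag{10}$$
in $\mathcal M_b$, naturally in $Y$. So for $N\in\mathcal M_a$, the maps $B(a):F_i'BN\to\kappa_iBN$ make $BN$ an object of $\mathcal D$.

For $M\in\mathcal D$, a map $M\to BN$ in $\mathcal M_b$ commutes with $a$ when two maps $F_i'M\to B\mathrm r_iN$ agree. By the first adjunction, this happens exactly when the corresponding map $M\to N$ commutes with $a$. This proves part 2.

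Part 1 is dual, using the universal property of induction and $\partial_iA\cong A\mathrm r_i$. Part 3 is associativity of $\rho'\circ N\circ\rho''$. Part 4 is (3), whose maps commute with $\iota$ and $\pi$. ∎

Exact adjoint pairs preserve Ext groups. Hence
$$\operatorname{Ext}^*_{\mathcal D}(AN,BN')=\operatorname{Ext}^*_{\mathcal M}(N,N')\qquad(N\in\mathcal M_b,\ N'\in\mathcal M_a).\tag{11}$$

For $m\in\widehat{\mathcal C}$ put $\Delta m=ABm=BAm$. Then $G\Delta m=m$, and (8) is exact for $\Delta m$ by (2). Taking $N=Am$ in (9) gives the first sequence of (1) in $\mathcal D$.

Let $m$ have weight $(\mu,\nu)$ and $n$ have weight $(\mu',\nu')$. By (11), $\operatorname{Ext}^*_{\mathcal D}(\Delta m,\Delta n)$ vanishes unless $(\mu',\nu')=(\mu+\alpha,\nu-\alpha)$ with $\alpha\in\mathsf Q^+$. In that case
$$\operatorname{Ext}^*_{\mathcal D}(\Delta m,\Delta n)=\operatorname{Ext}^*_{\mathcal M}(F''^\alpha m,F'^\alpha n).\tag{12}$$
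By noetherianity, each of these groups is finite-dimensional for $m,n\in\mathcal C$.

**Lemma 3.3.** *Every $M\in\widehat{\mathcal F}$ has a finite filtration, stable under $\operatorname{End}M$, with quotients $\Delta m$ for the weight components $m$ of $GM$.*

*Proof.* We may assume $M$ has a single total weight. Let $m$ be a component of $GM$ whose first weight $\mu$ is maximal. By (8), $b^X$ identifies the part of $M(X)$ of first weight $\mu$ with $X''m$. This gives $Bm\to M$ in $\mathcal M_b$, and hence $\Delta m\to M$.

The latter map is injective on the empty word. By (8), the snake lemma and induction on word length, it is injective and its cokernel lies in $\widehat{\mathcal F}$. Repeat with the cokernel. ∎

Similarly, a morphism $f$ in $\widehat{\mathcal F}$ is invertible as soon as $Gf$ is.

## 4. The raising functors

### 4.1. Adjoints on the ambient categories

On each of $\mathcal M,\mathcal M_a,\mathcal M_b,\mathcal D$, the functor $F_i$ preserves limits and colimits. It therefore has a left adjoint $L_i$ and a right adjoint $R_i$.

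**Lemma 4.1.** *These four actions are bosonic, and $L_i$ commutes with the forgetful functor $\mathcal D\to\mathcal M_b$. For $N\in\mathcal M_b$ there is a natural exact sequence in $\mathcal M$*
$$0\to N\circ\langle i\rangle\to L_iN\to E_i''N\to0.\tag{13}$$
*In particular, $L_i$ is exact on $\mathcal M_b$ and $\mathcal D$.*

*Proof.* On $\mathcal M$ we have $L_iN=N\circ\langle i\rangle$, and $\sigma$ splits (3). So $\mathcal M$ is bosonic. In general, taking right adjoints shows that an action is bosonic exactly when the conjugate maps $F_iR_j\to R_jF_i\oplus\delta_{ij}\prod_{k\ge0}1$ are invertible.

The right adjoint on $\mathcal M$ lifts to $\mathcal M_b$. Indeed, $F_i$ commutes with the left adjoint of $Y''$, so
$$\operatorname{Hom}_{\mathcal M}(N,Y''R_iM)\cong\operatorname{Hom}_{\mathcal M}(F_iN,Y''M).$$
Also $F_i$ commutes with $\mathrm r_Y$. Thus for $M\in\mathcal M_b$ there is a unique $b$ on $R_iM$ for which the counit commutes with $b$. The same bijection transfers (b) from $M$ to $R_iM$. It also shows that a map $N\to R_iM$ commutes with $b$ exactly when its adjoint does. So the conjugate maps for $\mathcal M_b$ are those for $\mathcal M$, and $\mathcal M_b$ is bosonic.

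Dually, the left adjoint on $\mathcal M$ lifts to $\mathcal M_a$. The left adjoint on $\mathcal M_b$ lifts to $\mathcal D$ in the same way. Here one views $a$ as a morphism $F_j'M\to\kappa_jM$, and uses $F_i\kappa_Y=\kappa_YF_i$ and
$$\operatorname{Hom}_{\mathcal M_b}(Y'L_iM,N)\cong\operatorname{Hom}_{\mathcal M_b}(Y'M,F_iN).$$
Hence $\mathcal M_a$ and $\mathcal D$ are bosonic.

For injective $J\in\mathcal M$, the sequence (9) for $J$ splits, since $BF_i''J$ is injective. Applying $\operatorname{Hom}_{\mathcal M_b}(N,-)$ gives a natural exact sequence
$$0\to\operatorname{Hom}(E_i''N,J)\to\operatorname{Hom}(L_iN,J)\to\operatorname{Hom}(N\circ\langle i\rangle,J)\to0.$$
This yields (13). ∎

### 4.2. The key exact sequence

Together with (13), the next result extends an exact sequence of Kang and Kashiwara [KK] from cyclotomic quotients to all categorical modules. The functor $B:\widehat{\mathcal C}\to\mathcal M_b$ is equivariant for $F''$. Let $\phi$ be its mate.

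**Proposition 4.2.** *For $m\in\mathcal C$ there is a natural exact sequence in $\mathcal M_b$*
$$0\to B(\langle i\rangle\otimes m)\to L_iBm\xrightarrow{\phi}BE_i''m\to0.\tag{14}$$

*Proof.* We may assume $m$ has a single weight. Write $Z_m=L_iBm$. We apply Lemma 2.1 to the second action.

*Step 1: the kernel of $b$.* For $n\in\widehat{\mathcal C}$, the map $\operatorname{Hom}(\phi,Bn)$ is the adjunction bijection $\operatorname{Hom}(E_i''m,n)\to\operatorname{Hom}(m,F_i''n)$. So $G\phi$ is invertible. The bosonic relation gives
$$F_jZ_m\cong Z_{F_j''m}\oplus\delta_{ij}Bm[u].\tag{15}$$
Evaluating on the empty word identifies $Z_m(j)$ with $W_{ji}m$. By (6), $b:Z_m(j)\to F_j''Z_m(\emptyset)$ becomes $\omega_{ji}$.

On the last summand of (15), $b$ is invertible. Induction on word length now shows that $b$ is surjective on $Z_m$, that $\kappa_jZ_m=0$ for $j\ne i$, and that $(\kappa_iZ_m)(X)\cong K(X''m)$.

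*Step 2: the structure maps of $\kappa_iZ_m$ are invertible.* By (15), it suffices to treat
$$\zeta=b\tau:K(F_j''m)=(\kappa_iZ_m)(j)\longrightarrow F_j''K(m).$$
We claim that $\operatorname{ev}\circ\zeta=q\cdot\operatorname{ev}$, where $x$ is the dot on $F_j''m$ and
$$q=Q_{ij}(u,x)\quad(j\ne i),\qquad q=-(u-x)^{-2}\quad(j=i).$$
Both sides are $u$-linear with torsion-free target. So it suffices to test on $u^Nv$, for $v\in F_j''m$ and $N\gg0$.

Put $y=\eta(v)\in Z_m(ji)$ and
$$e=\operatorname{ev}\circ b:Z_m(ji)\to F_j''m[u^{\pm1}].$$
Then $e(y)=v$, and $e$ carries $x_1,x_2$ to $x,u$. By the definition of $\sigma$, the element $u^Nv$ corresponds to $x_1^N\tau y\in Z_m(ij)$. We must therefore compute $e(\tau x_1^N\tau y)$.

For $j\ne i$ this is $u^NQ_{ij}(u,x)v$. For $j=i$, the relation $x_2\tau-\tau x_1=1$ gives $e(\tau y)=(u-x)^{-1}v$. Also
$$\tau x_1^N\tau=-\frac{x_2^N-x_1^N}{x_2-x_1}\,\tau .$$
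Since $x^N=0$, the result is $-u^N(u-x)^{-2}v$. This proves the claim.

Through the isomorphisms $s$ of Lemma 2.1, $\zeta$ becomes a polynomial $z\in\operatorname{End}(F_j''m)[u]$ satisfying
$$\beta_m\,z=q\,\beta_{F_j''m}.$$
The leading terms of $\beta_m$, $q$ and $\beta_{F_j''m}$ are $u^{-d}$, $tu^{-c_{ij}}$ and $u^{-d+c_{ij}}$, with $t\in\Bbbk^\times$. Hence $z=t$, and $\zeta$ is invertible.

*Step 3: the kernel of $\phi$.* The map $b$ is surjective on $Z_m$ and invertible on $BE_i''m$. So $\phi$ is surjective, by induction on word length. Let $U=\ker\phi$. Then $GU=0$, $b$ is surjective on $U$, and $\kappa_jU=\kappa_jZ_m$.

The length-one part of $U$ is $K(m)\cong\langle i\rangle\otimes m$. Projection onto it gives a map $U\to B(\langle i\rangle\otimes m)$. By Step 2 and (10), this induces an isomorphism on every $\kappa_j$: it does so on the empty word, and the structure maps on both sides are invertible. The five lemma and induction on word length show that the map is an isomorphism. ∎

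### 4.3. Reflections

A *reflection* of $M\in\mathcal D$ is a map $M\to\Pi M$ with $\Pi M\in\widehat{\mathcal F}$ that induces isomorphisms on $\operatorname{Ext}^*_{\mathcal D}(-,N)$ for all $N\in\widehat{\mathcal F}$. Reflections are unique and functorial.

If $0\to M_1\to M\to M_2\to0$ is exact and the ends have reflections, then so does $M$, and the reflected sequence is exact. To see this, push out along $M_1\to\Pi M_1$ and use $\operatorname{Ext}^1(M_2,\Pi M_1)=\operatorname{Ext}^1(\Pi M_2,\Pi M_1)$.

Let $\gamma:\mathcal M\to\widehat{\mathcal C}$ be left adjoint to $A$. Thus $\gamma(\langle X\rangle\otimes m)=E_X'm$, where $E_X'$ is left adjoint to $X'$. The unit extends to a map $g:AN\to A\gamma N$ in $\mathcal M_a$.

**Lemma 4.3.** *The map $Bg:BAN\to\Delta\gamma N$ is a reflection for $N=\langle X\rangle\otimes m$ with $m\in\mathcal C$. It is also a reflection if $\gamma N\in\mathcal C$ and $\gamma$ keeps a projective resolution of $N$ exact.*

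*Proof.* By Lemmas 3.2 and 3.3, it suffices to test with $\operatorname{Ext}^*_{\mathcal M_a}(-,An)$. In the first case, $Bg$ is the value at $Z=Bm$ of a natural map
$$A(\langle X\rangle\circ Z)\to A(E_X'Z)\qquad(Z\in\mathcal M).$$
Applying $\operatorname{Hom}(-,An)$ gives the map $\operatorname{Hom}(Z,X'An)\to\operatorname{Hom}(Z,\mathrm r_XAn)$ induced by $a^X$, which is bijective. Both functors of $Z$ are exact and preserve projectives, so we also get isomorphisms on Ext.

The second case follows by applying the first to each term of a resolution. ∎

**Theorem 4.4.** *The action of $\mathcal H$ on $\mathcal F$ extends to an action of the Kac–Moody 2-category by exact functors with nilpotent dots. The sequences (1) are exact in $\mathcal F$ for all $m\in\mathcal C$.*

*Proof.* Comparing right adjoints gives $L_iA\cong AL_i$. Applying $A$ to (14) gives
$$0\to BA(\langle i\rangle\otimes m)\to L_i\Delta m\to\Delta E_i''m\to0.\tag{16}$$
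The first term has reflection $\Delta E_i'm$. By Lemma 3.3, $E_i=\Pi L_i$ is therefore defined on all of $\mathcal F$. It is an exact left adjoint of $F_i$, and reflecting (16) gives the second sequence of (1). The dots are nilpotent by the first sequence.

We next show that, on $\Delta m$, the map $\omega_{ji}$ of $\mathcal F$ has the same kernel and cokernel as $\Delta(\omega'_{ji})$, where $\omega'$ belongs to the first action on $\mathcal C$. All the following identifications are $u$-linear. Read in reverse order, they also show that the reflections used exist.

1. Apply (6) to the inclusion $\mathcal F\subset\mathcal D$. Since $\mathcal D$ is bosonic, $\omega_{ji}$ is $\Pi$ of the map $F_jL_i\Delta m\to F_jE_i\Delta m$.
2. By (16) and the snake lemma, this has the same kernel and cokernel as $\Pi(F_jBg)$, where $g:A(\langle i\rangle\otimes m)\to AE_i'm$.
3. Apply (9) to $g$. The map $BF_j''g$ is a reflection, by Lemma 4.3 for $F_j''m$. So we may replace $\Pi(F_jBg)$ by $\Pi(BF_jg)$.
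4. The map $g$ is the mate $L_iAm\to AE_i'm$ of the equivariant functor $A:\widehat{\mathcal C}\to\mathcal M_a$. Since $\mathcal M_a$ is bosonic, (6) identifies $F_jg$ with $A\omega'_{ji}\circ(g\oplus1)$. As $B(g\oplus1)$ is a reflection, $\Pi(BF_jg)=\Delta(\omega'_{ji})$.

So $\omega_{ji}$ is invertible on $\Delta m$ for $j\ne i$. By Lemma 2.1, $\omega_{ii}$ is surjective with $u$-torsion-free kernel.

It remains to prove (7). By exactness it suffices to do so on $\Delta\ell$ for simple $\ell$, and we may apply $G$. We have an exact sequence
$$0\to K\to V_1\oplus\ell[u]\to V_2\to0,\qquad V_1=GE_iF_i\Delta\ell,\quad V_2=GF_iE_i\Delta\ell .$$
By (1), $\operatorname{length}V_1-\operatorname{length}V_2=d$.

The kernel of $\operatorname{ev}$ is torsion, so $\operatorname{ev}$ embeds $K$ in $\ell[u^{\pm1}]$. For $N\gg0$, $K$ contains $u^N\ell[u]$ with colength $N+d$. The only $u$-stable subobject of $\ell[u^{\pm1}]/u^N\ell[u]$ of that length is the kernel of $u^{N+d}$. Hence $\operatorname{ev}(K)=u^{-d}\ell[u]$, which is (7). ∎

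## 5. The abelian category: proof of Theorem A

We use a form of Dlab–Ringel standardization [DR].

**Lemma 5.1.** *Let $\Xi$ be a finite poset, and let $\mathcal C_\xi$ ($\xi\in\Xi$) be finite abelian categories. Let $\Delta$ be fully faithful linear functors from the categories $\operatorname{proj}\mathcal C_\xi$ to one abelian category. For projectives $p\in\mathcal C_\xi$ and $q\in\mathcal C_\theta$, suppose:*

- *$\operatorname{Hom}(\Delta p,\Delta q)$ is finite-dimensional, and is zero unless $\xi\le\theta$;*
- *$\operatorname{Ext}^1(\Delta p,\Delta q)$ is finite-dimensional, and is zero unless $\xi<\theta$.*

*Then the exact category $\mathcal E$ of objects filtered by the $\Delta p$ has a projective generator $P$, and its objects have finite projective resolutions. The functor $\operatorname{Hom}(P,-)$ embeds $\mathcal E$ fully and exactly in $\mathcal T=\operatorname{mod}\text{-}\operatorname{End}P$. The category $\mathcal T$ satisfies Theorem A(1), with strata $\mathcal C_\xi$ and standardization functors extending $\Delta$.*

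*Proof.* Let $q_\theta$ be a projective generator of $\mathcal C_\theta$. Start with $\Delta p$, and run through the $\theta>\xi$ in an order refining that of $\Xi$. At each step, replace the current object by its universal extension by copies of $\Delta q_\theta$. This kills $\operatorname{Ext}^1(-,\Delta q_\theta)$, and can create extensions only with strata above $\theta$.

The result is a projective $P(p)$ of $\mathcal E$ mapping onto $\Delta p$, with kernel in higher strata. Put $P=\bigoplus P(q_\xi)$. The horseshoe lemma gives finite resolutions, and hence the full embedding.

Let $\mathcal T_{\le\xi}$ be the common kernel of the functors $\operatorname{Hom}(P(q_\theta),-)$ for $\theta\not\le\xi$. It contains $\Delta q_\xi$. On it, $\operatorname{Hom}(\Delta q_\xi,-)=\operatorname{Hom}(P(q_\xi),-)$ is exact with kernel $\mathcal T_{<\xi}$. So $\mathcal T_{\le\xi}/\mathcal T_{<\xi}\simeq\mathcal C_\xi$, and the left adjoint sends $q_\xi$ to $\Delta q_\xi$. ∎

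Now let $\mathcal V,\mathcal W$ be bounded, so that each total weight involves finitely many strata. Put
$$\mathcal E=\{M\in\mathcal F:GM\text{ is projective}\}.$$
By Lemma 3.3 and (12), Lemma 5.1 applies to $\mathcal E$ in each weight. **Define $\mathcal V\odot\mathcal W$ to be the direct sum of the resulting categories $\mathcal T$.** Its projectives are the projective objects of $\mathcal E$, so it does not depend on choices.

By Theorem 4.4, $E_i$ and $F_i$ are exact biadjoint functors on $\mathcal E$. They therefore preserve its projectives, and the action extends to $\mathcal V\odot\mathcal W$. Parts 1 and 2 of Theorem A follow.

Finite resolutions identify $K_0(\operatorname{proj}(\mathcal V\odot\mathcal W))$ with $K_0(\mathcal E)$. The functors $G$ and $\Delta$ identify the latter with $K_0(\operatorname{proj}\mathcal C)$. Together with (1), this proves part 3. ∎

## 6. Regular modules: proof of Theorem B

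**Proposition 6.1.** *If $\mathcal V$ is regular, then $\operatorname{Ext}_{\mathcal D}^{>0}(P,M)=0$ for every projective $P$ of $\mathcal E$ and every $M\in\mathcal F$.*

*Proof.* Let $p=p'\boxtimes p''$ be projective of weight $(\mu,\nu)$. It suffices to find one $P\in\mathcal E$ with this vanishing and a surjection $P\to\Delta p$ with kernel in $\mathcal E$. Choose $h$ such that $\mathcal V_{\mu+\alpha}=0$ whenever $\alpha$ has height greater than $h$.

*Step 1.* Work in $\mathcal M_b$ for $\mathcal W$ alone, and let $R$ be the underlying algebra of $\mathcal W$. Put $N_0=p''$ and $T_0=BN_0$. Given $T_{k-1}$, map a projective of $\mathcal M$, finitely generated in each weight, onto its length-$k$ part. Let $N_k$ be the kernel. The resulting class in
$$\operatorname{Ext}^1_{\mathcal M}(T_{k-1},N_k)=\operatorname{Ext}^1_{\mathcal M_b}(T_{k-1},BN_k)$$
defines an extension $T_k$. Then $T=T_h$ is filtered by $BN_0,\dots,BN_h$, and is projective in $\mathcal M$ in lengths at most $h$.

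*Step 2.* We show that $N_k$ is projective over $\Bbbk[x_1,\dots,x_k]\otimes R$. By (10) and the snake lemma, $\kappa_YT$ is filtered by the $B\mathrm r_YN_l$. So $G\kappa_YT=N_k(Y)$ for $Y$ of length $k$, and
$$0\to\kappa_{Yi}T\to\mathrm r_i\kappa_YT\to F_i''\kappa_YT\to0$$
is exact.

Suppose $\kappa_YT$ is projective over $S=\Bbbk[x_1,\dots,x_k]\otimes\mathcal H\otimes R$ in lengths at most $h-k$. In lengths at most $h-k-1$, the middle term is then projective over $S[x_{k+1}]$. The right term is projective over $S$, so it has projective dimension at most one over $S[x_{k+1}]$. Hence the left term is projective. Induction on $k$ proves the assertion.

*Step 3.* By (5), $\langle X\rangle$ is coinduced from the polynomial subalgebra. So $\operatorname{Ext}^{>0}_{H_\alpha}(U,\langle X\rangle)=0$ whenever $U$ is projective over that subalgebra. By dimension shifting, the same holds with $\langle X\rangle$ replaced by any finitely generated module of finite projective dimension.

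For $n=n'\boxtimes n''\in\mathcal C$, projectivity of $N_k$ over $R$ gives
$$\operatorname{Ext}^*_{\mathcal M}(p'\boxtimes N_k,An)=\prod_\alpha\operatorname{Ext}^*_{H_\alpha}\big(n''^*\otimes_RN_k,\ \operatorname{Hom}(p',F^\alpha n')\big).$$
By Step 2 and regularity, this vanishes in positive degrees. Every simple object is an outer product, so the vanishing holds for all $n\in\mathcal C$.

Take a resolution of $p'\boxtimes N_k$ by projectives that are finitely generated in each weight. By boundedness, $\gamma$ takes it to a complex in $\operatorname{proj}\mathcal C$. The vanishing says that this complex resolves a projective, namely $\gamma(p'\boxtimes N_k)$. By Lemma 4.3, $A(p'\boxtimes T)$ has a reflection $P$ filtered by the $\Delta\gamma(p'\boxtimes N_k)$, with top quotient $\Delta p$.

Finally, (11) gives
$$\operatorname{Ext}^{>0}_{\mathcal D}(P,\Delta n)=\operatorname{Ext}^{>0}_{\mathcal M}(p'\boxtimes T,An)=0.$$
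In lengths at most $h$ this holds by projectivity, and in greater lengths by the choice of $h$. Now use Lemma 3.3. ∎

By Lemma 3.3 and the horseshoe lemma, every object of $\mathcal F$ now has a resolution by projectives of $\mathcal E$, with syzygies in $\mathcal F$. These resolutions compute Ext in both $\mathcal D$ and $\mathcal V\odot\mathcal W$. So $\mathcal F$ embeds in $\mathcal V\odot\mathcal W$ exactly and equivariantly, preserving all Ext groups. The first paragraph of Theorem B follows from Theorem 4.4 and (12).

It remains to prove the three assertions about regularity.

**Finite type and $A_\infty$.** Each $H_\alpha$ is a KLR algebra of finite type, so it has finite global dimension [McN].

**Cyclotomic categories.** The category $\mathcal L(\Lambda)$ is a categorical module in which $E_i$ is restriction [KK, We]. Hence $F^\alpha m=\bigoplus_iE_iF^\alpha m$ as $H_\alpha$-modules, for $\alpha\ne0$. Sequences (13) and (14) give exact sequences with the same middle term:
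$$0\to F^{\alpha-\alpha_i}m\circ\langle i\rangle\to Z\to E_iF^\alpha m\to0,$$
$$0\to\langle i\rangle\circ F^{\alpha-\alpha_i}m\to Z\to F^\alpha E_im\to0.$$
Regularity follows by induction on the height of $\alpha$, and then downward induction on the weight of $m$.

**Products.** Let $\mathcal V$ and $\mathcal W$ both be regular, and let $m=m'\boxtimes m''$. Then
$$GF^\alpha\Delta m=\bigoplus_\beta F^\beta m'\circ F^{\alpha-\beta}m''$$
has finite projective dimension over $H_\alpha$. On each stratum, $\operatorname{Hom}(P,\Delta-)$ is exact, so it is represented by a projective. By Lemma 3.3, $\operatorname{Hom}(P,F^\alpha\Delta m)$ therefore has finite projective dimension. Every simple object of $\mathcal V\odot\mathcal W$ is a quotient of some such $\Delta m$, with kernel in lower strata. Induction on the stratum completes the proof. ∎

## 7. The monoidal structure: proof of Theorem C

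All categorical modules are now regular.

### 7.1. Functoriality and unit

A morphism is a weight-preserving $\mathcal H$-equivariant linear functor between categories of projectives whose mates are invertible. Its extension to all modules has an exact, $\mathcal H$-equivariant right adjoint.

Given morphisms $\Phi,\Psi$, the functor $\Phi\boxtimes\Psi$ and its right adjoint act pointwise on $\mathcal D$. They remain adjoint, and both commute with the $F_i$. The left adjoint preserves $\mathcal E$, where (8) splits pointwise. The right adjoint is exact and preserves $\mathcal F$.

By Proposition 6.1, the left adjoint therefore preserves the projectives of $\mathcal E$. Its mates are invertible because its right adjoint commutes with the $F_i$. This defines $\Phi\odot\Psi$, compatibly with composition and natural transformations.

The unit is the category of vector spaces in weight zero. If either factor is the unit, then (8) makes $a$ or $b$ invertible, and $G$ is an equivariant equivalence.

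### 7.2. A common target for all bracketings

Given $\mathcal V_1,\dots,\mathcal V_r$, write $F_i^k$ for the action on the $k$th factor. An object of $\mathcal N_r$ is a linear functor
$$N:\mathcal H\to\operatorname{proj}(\mathcal V_1\boxtimes\dots\boxtimes\mathcal V_r)$$
with an $r$-step filtration of each $\mathrm r_iN$, whose quotients are identified, from the bottom up, with $F_i^1N,\dots,F_i^rN$. Morphisms preserve these data. Note that $\mathcal E$ is a full subcategory of $\mathcal N_2$.

For a bracketing $t$, let $\mathcal T_t$ be the iterated product. Define
$$G_t:\operatorname{proj}\mathcal T_t\to\operatorname{proj}(\mathcal V_1\boxtimes\dots\boxtimes\mathcal V_r),\qquad G_{t_1t_2}=(G_{t_1}\boxtimes G_{t_2})\,G.\tag{17}$$
The sequences (8) filter $G_tF_i$ by the $F_i^kG_t$. So $\Gamma_t(P)(X)=G_t(XP)$ defines an $\mathcal H$-equivariant functor $\Gamma_t:\operatorname{proj}\mathcal T_t\to\mathcal N_r$.

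For $r=3$ we enlarge the sources. By Theorem B, $(\mathcal V_1\odot\mathcal V_2)\boxtimes\mathcal V_3$ contains the objects of $\mathcal F(\mathcal V_1,\mathcal V_2)$ equipped with an action of the algebra of $\mathcal V_3$. Those whose value on the empty word is projective over all three factors form an extension-closed subcategory containing the projectives. Let $\mathcal E_{(12)3}\subset\mathcal F(\mathcal V_1\odot\mathcal V_2,\mathcal V_3)$ consist of the objects with values in this subcategory. Define $\mathcal E_{1(23)}$ similarly.

Objects of either category are functors $M(X;Y)$ of an outer word $X$ and an inner word $Y$. The functor $\Gamma$ extends by $\Gamma M=M(-;\emptyset)$.

By Lemma 3.3, these objects are filtered by objects $\Delta\Delta p$ with $p$ projective. Applying Theorem A(1) twice covers each $\Delta\Delta p$ by a projective of $\mathcal T_t$, with kernel in $\mathcal E_t$. By Proposition 6.1, the projective objects of $\mathcal E_t$ are therefore exactly those of $\mathcal T_t$. Also, a three-term complex in $\mathcal E_t$ is short exact if and only if it is so at $(\emptyset;\emptyset)$.

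**Lemma 7.1.** *$\Gamma_t$ is fully faithful for the left-normed bracketing, for every $r$. The functor $\Gamma$ is also fully faithful on $\mathcal E_{(12)3}$ and on $\mathcal E_{1(23)}$.*

*Proof.* By induction on $r$, an object is a functor $M(X;Y)$ with outer maps
$$a:M(X;Yi)\to M(iX;Y),\qquad b:M(iX;Y)\to F_i^rM(X;Y),$$
and inner $(r-1)$-step filtrations on $M(X;iY)$. Morphisms are the natural transformations preserving these data. We recover all the data functorially from $N=\Gamma M$.

The top quotient of the filtration gives $N$ its map $b$. By (c) and exactness of (8), $a^Y$ identifies $M(-;Y)$ with $\kappa_YN$ in $\mathcal M_b$, naturally in $Y$. The outer $a$ becomes an inclusion.

The maps $a^Y:M(X;ZY)\to M(YX;Z)$ form an injective morphism of filtered functors of $Z$, so they are injective on graded pieces. Take $Z=i$. This shows that the inner filtration on $M(X;iY)$, and the identifications of its quotients, are induced from $N(iYX)$.

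The argument for $\mathcal E_{1(23)}$ is dual, with $\partial$ in place of $\kappa$. ∎

**Lemma 7.2.** *$\mathcal E_{(12)3}$ and $\mathcal E_{1(23)}$ have the same essential image in $\mathcal N_3$.*

*Proof.* An object $M$ of $\mathcal E_{1(23)}$ has short exact sequences
$$F_i^1M(X;Y)\xrightarrow{a_1}M(iX;Y)\xrightarrow{b_{23}}M(X;Yi),$$
$$F_i^2M(X;Y)\xrightarrow{a_2}M(X;iY)\xrightarrow{b_3}F_i^3M(X;Y).$$
Each row satisfies (a)–(c), and the maps of the first row commute with those of the second.

Put $N=M(-;\emptyset)$ and $b=b_3b_{23}$. Since $bb=b_3b_3b_{23}b_{23}$, this satisfies (b). There is an exact sequence
$$0\to F_i^1N\xrightarrow{a_1}\kappa_iN\xrightarrow{b_2}F_i^2N\to0,\qquad\text{where }a_2b_2=b_{23}.\tag{18}$$
It is a sequence in $\mathcal M_b$. Indeed, $b\tau a_1=b_3a_1b_{23}=a_1b$. Also $a_2$ is injective, and on $\kappa_iN$ we have
$$a_2b_2\,b\tau=b_3b_{23}b_{23}\tau=b_3\tau b_{23}b_{23}=b_3\tau a_2b_{23}b_2=a_2\,bb_2.$$

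By the snake lemma and induction on $Y$, each $\kappa_YN$ is filtered in $\mathcal M_b$ by objects obtained from $N$ by applying functors $F^1,F^2$. So $b$ is surjective on every $\kappa_YN$, and $\kappa_Y$ keeps (18) exact.

Define $M'(X;Y)=(\kappa_YN)(X)$. Its outer sequence is
$$0\to\kappa_{Yi}N\to\mathrm r_i\kappa_YN\to F_i^3\kappa_YN\to0,$$
which satisfies (a)–(c) by Lemma 3.1. Its inner sequence is $\kappa_Y$ applied to (18). The inner and outer maps commute by functoriality.

It suffices to check the inner relations for $Y=\emptyset$. Relation (a) is given. Relation (b) follows from $a_2b_2=b_{23}$ and $a_2a_2b_2b_2=b_{23}b_{23}$. For (c),
$$a_2b_2\tau a_1=b_{23}\tau a_1=a_1b_{23}=a_2a_1b_2.$$
Thus $M'\in\mathcal E_{(12)3}$ and $\Gamma M'=\Gamma M$.

Reversing all arrows and the order of the factors preserves the relations, and gives the opposite inclusion. ∎

### 7.3. Coherence

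The two lemmas give an $\mathcal H$-equivariant equivalence of exact categories $\mathcal E_{(12)3}\simeq\mathcal E_{1(23)}$. Restricting to projectives gives the associator
$$(\mathcal V_1\odot\mathcal V_2)\odot\mathcal V_3\simeq\mathcal V_1\odot(\mathcal V_2\odot\mathcal V_3),$$
together with an identification of the two functors $\Gamma$. Its mates are invertible because it is an equivalence.

Say that a functor between two bracketed products lies *over $\mathcal N_r$* if it comes with such an identification. By (17), this structure is preserved by composition, by tensoring with identities, and by substituting products for the factors. The unit equivalences have it too, after deleting zero filtration steps.

Every bracketing is joined to the left-normed one by associators, so every $\Gamma_t$ is fully faithful. Hence any two parallel functors over $\mathcal N_r$ are related by a *unique* isomorphism over $\mathcal N_r$. The same holds for functors over the map between categories $\mathcal N_r$ induced by morphisms of the factors.

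Existence of these isomorphisms supplies the pseudonaturality constraints, the pentagon isomorphism and the unit isomorphisms. Uniqueness gives every coherence equation between them. This proves Theorem C. ∎

## 8. Proof of Theorem D

We use [LW, Theorem A]. With our order of factors, it says that a categorical module is equivalent to Webster's if the following hold.

1. It is stratified as in Theorem A(1), with exact standardization functors. The strata are indexed by tuples of weights, ordered by dominance of partial sums.
2. The associated graded category is $\mathcal L(\Lambda_1)\boxtimes\dots\boxtimes\mathcal L(\Lambda_r)$.
3. $E_i\Delta m$ and $F_i\Delta m$ are filtered by the $\Delta E_i^km$ and the $\Delta F_i^km$, respectively.

Let $\mathcal T$ be our $r$-fold product, and let $\Delta_r$ be the iterated standardization functor. It is exact by Theorem B, and iterating (1) gives condition 3.

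The functor $\Delta_r$ does not depend on the bracketing. It suffices to check this for three factors and for projective $p$ of a single weight. There, Lemma 3.3 characterizes $\Delta\Delta p$ as the object whose value at $(\emptyset;\emptyset)$ is $p$.

Bracket the product as $(1,\dots,k)(k+1,\dots,r)$. By (12) and Theorem B, $\operatorname{Ext}^*(\Delta_rp,\Delta_rq)\ne0$ forces the $k$th partial sum of weights for $q$ to dominate that for $p$. This holds for every $k$. When the tuples of weights agree, induction on $r$ and the Künneth formula give $\operatorname{Ext}^*(\Delta_rp,\Delta_rq)=\operatorname{Ext}^*(p,q)$.

So Lemma 5.1 applies to the $\Delta_rp$ with the dominance order. By iterating Theorem A(1), the projectives of $\mathcal T$ are filtered by such objects, and each $\Delta_rp$ is a quotient of a projective with kernel so filtered. The category produced by Lemma 5.1 is therefore $\mathcal T$ itself. This gives conditions 1 and 2. ∎
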